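\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\dist}{\mathsf{dist}}
\newcommand{\KL}{\mathrm{KL}}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[Euclidean distortion of Procrustes distances]{Euclidean distortion of Procrustes distances and nonnegatively curved spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, up to a factor $\sqrt{\log d}$, how far a quotient of $\R^d$ by a closed group of isometries can be from a subset of Hilbert space. Every such quotient, and more generally every $d$-dimensional Alexandrov space of nonnegative curvature, embeds with distortion $O(\sqrt{d\log d})$. No assumption is made on the group, the volume or the diameter. This bound was known for flat tori, some of which require distortion of order $\sqrt d$. The proof rests on Procrustes alignment to a reference point. We attach Gaussian-type measures to each point, regularize them by a convex program for the Bures--Wasserstein distance, and use the resulting Cholesky factors as coordinates. The same program shows that any $n$ points of a $2$-Wasserstein space embed with distortion $O(\sqrt{\log n})$, which is optimal.
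\end{abstract}

\maketitle

\section{Introduction}
A {\it Procrustes distance} compares two vectors after they have been aligned as well as possible by a group of symmetries. Such distances arise in shape analysis, phase retrieval and optimal transport. Our starting point is the work of Gunasingam and Wong \cite{GW26}, who express the classical and adapted $2$-Wasserstein distances between centered Gaussian processes as
\begin{equation}\label{eqn:GW}
\min_Q\|L-MQ\|_{\mathrm F}.
\end{equation}
Here $L$ and $M$ are Cholesky factors of the covariances, and $Q$ ranges over all orthogonal matrices in the classical case (see also \cite{BJL19}) and over block diagonal ones in the adapted case. Once the factors are aligned, distances and geodesics are computed as in a Euclidean space.

In this paper we study how far such spaces are from being Euclidean globally. For a closed group $G$ of isometries of $\R^d$, the {\it orbit space} $\R^d/G$ carries the metric
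\begin{equation}\label{eqn:orbit}
\dist([x],[y]):=\min_{g\in G}\|x-gy\|.
\end{equation}
The {\it Euclidean distortion} $c_2(X)$ of a metric space $X$ is the infimum of those $D$ for which some map $f$ into a Hilbert space satisfies $\dist(x,y)\le\|f(x)-f(y)\|\le D\,\dist(x,y)$ for all $x,y$. By John's theorem, $c_2(X)\le\sqrt d$ for every $d$-dimensional normed space. We ask for the corresponding bound for orbit spaces, and for the larger class of $d$-dimensional Alexandrov spaces of nonnegative curvature.

The case of flat tori, where $G$ is a lattice, is well studied. Khot and Naor \cite{KN06} found tori with distortion at least $c\sqrt d$. Haviv and Regev \cite{HR13} proved the upper bound $O(d\sqrt{\log d})$, and Agarwal, Regev and Tang \cite{ART20} improved it to $O(\sqrt{d\log d})$. For discrete groups, Eriksson-Bique \cite{EB18} obtained a bound that is exponential in a power of $d$. He conjectured that a bound depending only on the dimension holds for Alexandrov spaces, and Zolotov \cite{Z19} proved this, leaving the order of growth open. For compact groups, estimating $c_2(\R^d/G)$ is a main problem of bilipschitz invariant theory \cite{CIM24}. Sharp values are known for a few families \cite{BDMQV25,CIMW26}, and Anderson \cite{A26} compares the distortions for different numbers of copies of one representation. We know of no polynomial bound in the literature that covers all compact groups, or all manifolds of nonnegative sectional curvature.

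\subsection{Summary of contributions}
Our main result, Theorem \ref{thm:main}, states that
\begin{equation}\label{eqn:main.intro}
c_2(X)\le C\sqrt{d\log d},\qquad d\ge2,
\end{equation}
with an absolute constant $C$, whenever $X$ is
\begin{enumerate}
\item[(i)] an orbit space $\R^d/G$, or
\item[(ii)] a $d$-dimensional Alexandrov space of nonnegative curvature, for example a complete Riemannian manifold of nonnegative sectional curvature.
\end{enumerate}
Together with \cite{KN06}, this shows that the worst distortion in either class is $d^{1/2+o(1)}$. We do not remove the factor $\sqrt{\log d}$, which is also present in \cite{ART20}, and we do not estimate the dimension of the target.

In Section \ref{sec:prelim} we isolate the property, shared by \eqref{eqn:GW}, that drives the proof: all points can be aligned simultaneously to any one reference point. Section \ref{sec:smoothing} uses the fact that the squared Bures--Wasserstein distance is convex in the covariances and Euclidean in the aligned factors. We may therefore find covariances by convex duality and then embed by their factors (Theorem \ref{thm:smoothing}). Diagonal covariances suffice for this.

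The covariances come from Gaussian-type measures on $X$, introduced in Section \ref{sec:Gaussian}. Their entropy $\Theta(x,r)$ is monotone in the scale $r$, and its total drop is $O(d\log d)$. In Section \ref{sec:distortion} we show that the cost of separating points at one scale is governed by the drop of $\Theta$ near that scale. The costs then telescope to give \eqref{eqn:main.intro}. In Section \ref{sec:finite}, a shorter version of the argument gives
\begin{equation}\label{eqn:finite.intro}
c_2(S)\le C\sqrt{\log n}
\end{equation}
for every $n$-point subset $S$ of a Wasserstein space $(\mathcal P_2(\R^k),\mathcal W_2)$. This improves the general bound $O(\log n)$ of Bourgain \cite{B85} and is optimal for $k\ge3$.

Several ingredients are borrowed. The duality with Markov chains in Section \ref{sec:smoothing} follows Ball \cite{B92}. Lemma \ref{lem:resolvent} is a form of the Markov type $2$ property of nonnegative curvature, due to Ohta \cite{O09}, and the inequality in its proof is that of Lang--Schroeder \cite{LS97} and Sturm \cite{S99}. Entropy increments are used to compare transition kernels in \cite{BDKY15}. Charging scales to the growth of a monotone quantity is the principle of measured descent \cite{KLMN05}. Monotone packing numbers of Alexandrov spaces appear in \cite{LN20}, and $e^{\Theta}$ is a functional separation number in the spirit of \cite{AS21}.

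\begin{table}[h!]
\begin{center}
\begin{tabular}{c|l}
Symbol & Meaning\\ \hline
$|xy|$, $[x,z]_\lambda$ & Distance; point at fraction $\lambda$ of a geodesic from $x$ to $z$\\
$\psi_{xy}(z)$ & $|yz|^2-|xz|^2$\\
$\Gamma_p(x,y)$ & $\frac12(|px|^2+|py|^2-|xy|^2)$\\
$g_{x,r}(z)$ & $\exp(-|xz|^2/2r^2)$\\
$\Theta(x,r)$, $m(x,r)$ & Entropy \eqref{eqn:entropy} and its local drop \eqref{eqn:drop}
\end{tabular}
\end{center}
\caption{Notation.}
\end{table}

\section{Preliminaries}\label{sec:prelim}
We use the notation of the table above. Balls $B(x,r)$ are closed, and a {\it dyadic} number is an element of $2^{\Z}$. The letters $C,c$ denote positive absolute constants and $\cH$ denotes a Hilbert space; all three may change from line to line.

\subsection{Procrustes alignment}
\begin{definition}[Aligned space]
A metric space $X$ is $d$-aligned if for every $p\in X$ there is a map $\ell_p:X\to\R^d$ such that
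\[
\|\ell_p(x)\|=|px|\quad\text{and}\quad\|\ell_p(x)-\ell_p(y)\|\ge|xy|,\qquad x,y\in X.
\]
It is aligned if it is $d$-aligned for some $d$.
\end{definition}

\begin{example}\label{eg:aligned}{\ }
\begin{enumerate}
\item[(i)] The space $\R^d/G$ is $d$-aligned. Put $\ell_{[p]}([x])=gx-p$, where $g$ minimizes $\|p-gx\|$. The segment from $p$ to $gx$ projects to a geodesic, so the space is geodesic. For \eqref{eqn:GW} these are the geodesics of \cite[Section 3.1]{GW26}.
\item[(ii)] An Alexandrov space of nonnegative curvature and dimension $d\ge2$ is geodesic, and \cite[Proposition 10.6.10]{BBI01} states that it is $d$-aligned. On a manifold, one takes for $\ell_p(x)$ the initial velocity of a minimizing geodesic from $p$ to $x$ and applies Toponogov's theorem.
\item[(iii)] A finite subset of $(\mathcal P_2(\R^k),\mathcal W_2)$ is aligned. By gluing couplings, choose random vectors $Y_x$ with law $x$ such that each pair $(Y_p,Y_x)$ is optimally coupled, and put $\ell_p(x)=Y_x-Y_p\in L^2$.
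\end{enumerate}
\end{example}

\begin{lemma}[Consequences of alignment]\label{lem:aligned}
Let $X$ be $d$-aligned.
\begin{enumerate}
\item[(i)] An $\eta$-separated subset of $B(x,R)$ has at most $(1+2R/\eta)^d$ points.
\item[(ii)] If $U\subset S\subset X$ are finite, every map $U\to\cH$ extends to $S$ with the same Lipschitz constant.
\item[(iii)] If $p=[x,z]_\lambda$ and $p'=[x,z']_\lambda$, then for all $y\in X$,
\begin{gather}
(1-\lambda)\Gamma_p(x,y)+\lambda\Gamma_p(z,y)\ge0,\label{eqn:opposite}\\
\Gamma_x(y,p)\le\lambda\Gamma_x(y,z),\qquad\psi_{xy}(p)\ge(1-\lambda)|xy|^2+\lambda\psi_{xy}(z),\label{eqn:concave}\\
|pp'|\ge\lambda|zz'|.\label{eqn:expand}
\end{gather}
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Apply $\ell_x$ and compare volumes. (ii) To extend $f$ to a new point $p$, extend $f\circ\ell_p^{-1}$ from $\ell_p(U)$ to the origin by Kirszbraun's theorem.

(iii) We have $\|\ell_p(x)-\ell_p(z)\|\ge|xz|=\|\ell_p(x)\|+\|\ell_p(z)\|$, so $(1-\lambda)\ell_p(x)+\lambda\ell_p(z)=0$. Since $\Gamma_p(v,y)\ge\langle\ell_p(v),\ell_p(y)\rangle$ for all $v$, we get \eqref{eqn:opposite}. Both inequalities in \eqref{eqn:concave} are rearrangements of it. Applying the first one twice gives $\Gamma_x(p,p')\le\lambda^2\Gamma_x(z,z')$, which is \eqref{eqn:expand}.
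\end{proof}

\subsection{Cholesky factors and maps into Hilbert space}
The Bures--Wasserstein distance between $LL^\intercal$ and $MM^\intercal$ has square $\|L\|_{\mathrm F}^2+\|M\|_{\mathrm F}^2-2\|L^\intercal M\|_*$, where $\|\cdot\|_*$ is the nuclear norm \cite[Section 2.2]{GW26}. We regard a probability vector $F$ as a diagonal covariance matrix, with factor $\sqrt F$ taken entrywise. Such factors are already aligned, and the distance is Hellinger's:
\begin{equation}\label{eqn:BW}
\dist_{\mathrm{BW}}(F,F')=\|\sqrt F-\sqrt{F'}\|.
\end{equation}
Its square is jointly convex in $(F,F')$. We write $\Ent(F)=-\langle F,\log F\rangle$ and $\KL(F\,\|\,F')=\langle F,\log F-\log F'\rangle$.

Since the Gaussian kernel is positive definite, for $a>0$ there is a map $T_a$ from $\cH$ into the sphere of radius $a$ of a Hilbert space with $\|T_au-T_av\|^2=2a^2(1-e^{-\|u-v\|^2/2a^2})$. In particular,
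\begin{equation}\label{eqn:truncation}
\tfrac34\min\{\|u-v\|,a\}\le\|T_au-T_av\|\le\|u-v\|.
\end{equation}
If $\|u\|=\|v\|=a$ and $s,t\ge0$, then
\begin{equation}\label{eqn:cutoff}
\|su-tv\|^2=a^2(s-t)^2+st\|u-v\|^2\ge\tfrac14(s+t)^2\|u-v\|^2.
\end{equation}
The next lemma is a standard partition of unity argument. We prove it in the appendix.

\begin{lemma}[Localization]\label{lem:local}
Let $S$ be finite and $d$-aligned, and let $a>0$. Suppose that a $1$-Lipschitz map $f_U:U\to\cH$ is given for each $U\subset S$ with $\diam U\le50da$. Then there is a $2$-Lipschitz map $f:S\to\cH$ such that each pair with $|xy|\le a$ lies in some such $U$ with $\|f(x)-f(y)\|\ge\frac12\|f_U(x)-f_U(y)\|$.
\end{lemma}

\section{Smoothing in the Bures--Wasserstein distance}\label{sec:smoothing}
In this section we show that a family of probability vectors with controlled relative entropies becomes Lipschitz for \eqref{eqn:BW} after a suitable local averaging.

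\begin{theorem}[Smoothing]\label{thm:smoothing}
Let $U$ be a finite aligned space and let $h,\sigma>0$. For $x\in U$, let $P_x$ be a probability vector and $Q_x$ a sub-probability vector on a fixed finite set. Suppose that
\[
\KL(P_y\,\|\,Q_x)\le h\,(1+|xy|^2/\sigma^2),\qquad x,y\in U.
\]
Then there is a stochastic matrix $\kappa$ on $U$ such that, with $F_x:=\sum_y\kappa(x,y)P_y$,
\[
\sum_y\kappa(x,y)|xy|^2\le\sigma^2\quad\text{and}\quad\dist_{\mathrm{BW}}(F_x,F_y)\le\sqrt h\,|xy|/\sigma,\qquad x,y\in U.
\]
\end{theorem}

The dual variables of this problem are weights $\pi(x)>0$ on points and $w(x,y)>0$ on unordered pairs. Let $\Pi=\diag(\pi)$, let $(\mathsf Lf)(x)=\sum_yw(x,y)(f(x)-f(y))$, and put
\begin{equation}\label{eqn:resolvent}
\kappa:=(\Pi+\mathsf L)^{-1}\Pi,\qquad W:=\sum_{\{x,y\}}w(x,y)|xy|^2.
\end{equation}
This $\kappa$ is the resolvent of an irreducible reversible Markov chain. It is stochastic, its entries are positive, and $\Pi\kappa$ is symmetric.

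\begin{lemma}\label{lem:resolvent}
We have $\sum_{x,y}\pi(x)\kappa(x,y)|xy|^2\le2W$.
\end{lemma}
\begin{proof}
Attach to each vertex $x$ a copy, located at the same point, by an edge of weight $\pi(x)$. The sum over all edges of weight times squared length is still $W$. Now remove the original vertices one at a time by Cholesky elimination in the graph Laplacian. Removing a vertex $p$ replaces its edges $\{p,x_i\}$, of weights $w_i$, by edges $\{x_i,x_j\}$ of weights $w_iw_j/\bar w$, where $\bar w=\sum_iw_i$. The sum does not increase, because
\[
\sum_{i<j}\frac{w_iw_j}{\bar w}|x_ix_j|^2\le\sum_{i<j}\frac{w_iw_j}{\bar w}\|\ell_p(x_i)-\ell_p(x_j)\|^2\le\sum_iw_i|px_i|^2.
\]
The final Laplacian is the Schur complement $\Pi-\Pi(\Pi+\mathsf L)^{-1}\Pi$, whose edge weights are $\pi(x)\kappa(x,y)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:smoothing}]
Rescale so that $\sigma=1$. The constraints, with the second one squared, are convex and continuous on the compact convex set of stochastic matrices. By the minimax theorem, it suffices to find for all positive weights $\pi,w$ a matrix $\kappa$ with
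\begin{equation}\label{eqn:dual}
\sum_{x,y}\pi(x)\kappa(x,y)|xy|^2+\frac4h\sum_{\{x,y\}}w(x,y)\dist^2_{\mathrm{BW}}(F_x,F_y)\le\sum_x\pi(x)+4W.
\end{equation}
Take $\kappa$ from \eqref{eqn:resolvent}. Then $\mathsf LF=\Pi(P-F)$, and the $F_x$ have a common support, which contains that of every $P_y$. Since $4(\sqrt a-\sqrt b)^2\le(a-b)(\log a-\log b)$,
\begin{align*}
4\sum_{\{x,y\}}w(x,y)\dist^2_{\mathrm{BW}}(F_x,F_y)&\le\sum_x\pi(x)\langle P_x-F_x,\log F_x\rangle\\
&\le\sum_x\pi(x)\big(\Ent(F_x)-\Ent(P_x)\big)\\
&\le\sum_{x,y}\pi(x)\kappa(x,y)\KL(P_y\,\|\,Q_x).
\end{align*}
The second line uses $\langle P_x,\log F_x\rangle\le-\Ent(P_x)$. The third uses $\Ent(F_x)\le-\langle F_x,\log Q_x\rangle$ and the symmetry of $\Pi\kappa$. By Lemma \ref{lem:resolvent}, the last sum is at most $h(\sum_x\pi(x)+2W)$, and the first term of \eqref{eqn:dual} is at most $2W$.
\end{proof}

\section{Gaussian measures on aligned spaces}\label{sec:Gaussian}
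In this section and the next, $X$ is a $d$-aligned geodesic space and $K:=C_0d$, where $C_0$ is a large integer constant. It is chosen after all other constants, none of which depends on it.

\subsection{Entropy}
A {\it packing at scale $r$} is a finitely supported measure $\rho\ge0$ that gives mass at most $1$ to every set of diameter at most $r/K^3$. Define
\begin{equation}\label{eqn:entropy}
Z(x,r):=\sup_\rho\int g_{x,r}\,d\rho,\qquad\Theta(x,r):=\log Z(x,r),
\end{equation}
where $\rho$ ranges over these packings. The resolution is chosen so that
\begin{equation}\label{eqn:small.move}
\big||xz|^2-|xz'|^2\big|\le7r^2/K\quad\text{if }|xz|\le3K^2r\text{ and }|zz'|\le r/K^3.
\end{equation}
By \eqref{eqn:expand}, for any $x$ and $0<\lambda\le1$, the map $[x,\cdot]_\lambda$ sends packings at scale $r$ to packings at scale $\lambda r$.

\begin{lemma}\label{lem:entropy}
The function $\Theta(x,\cdot)$ is nonincreasing and takes values in $[0,5d\log K]$. Moreover, some packing $\rho$ at scale $r$, supported in $B(x,Kr)$, has $\int g_{x,r}\,d\rho\ge(1-2/K)Z(x,r)$.
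\end{lemma}
\begin{proof}
Monotonicity follows from $g_{x,\lambda r}([x,z]_\lambda)=g_{x,r}(z)$, and a point mass at $x$ shows that $Z\ge1$. By Lemma \ref{lem:aligned}(i), every packing at scale $r$ satisfies $\rho(B(x,tr))\le(5tK^3)^d$ for $t\ge1$. The complement of $B(x,Kr)$ therefore contributes at most $\sum_{t\ge K}(10t^4)^de^{-t^2/2}\le1/K$ to the integral. This gives the last claim, and also $Z\le(5K^4)^d+1\le K^{5d}$.
\end{proof}

At this resolution, one packing is nearly optimal for many centers at once, and so is one solution of the dual covering problem. The proof is in the appendix.

\begin{lemma}[Common optimizers]\label{lem:common}
Let $U\subset X$ be finite with $\diam U\le K^2r$, and let $U^+=\bigcup_{x\in U}B(x,Kr)$.
\begin{enumerate}
\item[(i)] Some packing $\rho$ at scale $r$, supported in $U^+$, satisfies $\int g_{x,r}\,d\rho\ge e^{-12/K}Z(x,r)$ for all $x\in U$.
\item[(ii)] Let $Y\subset U^+$ be finite. Let $\cA$ be the family of nonempty subsets of $Y$ of diameter at most $r/K^3$, and fix a point $z_A$ in each $A\in\cA$. There are weights $\nu(A)\ge0$ such that
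\[
\sum_{A\ni z}\nu(A)\ge1\quad(z\in Y),\qquad\sum_A\nu(A)g_{x,r}(z_A)\le2Z(x,r)\quad(x\in U).
\]
\end{enumerate}
\end{lemma}

\subsection{Gaussian estimates}
\begin{definition}[Gaussian measure]
A probability measure $\mu$ is $(x,r,\vartheta)$-Gaussian if $e^{\vartheta}\mu/g_{x,r}$ is a packing at scale $r$.
\end{definition}

If $\rho$ is a packing at scale $r$ with $\int g_{x,r}\,d\rho\ge e^\vartheta$, then $g_{x,r}\rho$, normalized, is such a measure. The image of an $(x,r,\vartheta)$-Gaussian measure under $[x,\cdot]_\lambda$ is $(x,\lambda r,\vartheta)$-Gaussian. For every $(x,r,\vartheta)$-Gaussian $\mu$ and every $y$, the definition of $\Theta$ gives
\begin{equation}\label{eqn:change.center}
\int e^{-\psi_{xy}/2r^2}\,d\mu\le e^{\Theta(y,r)-\vartheta}.
\end{equation}
We also use the following consequence of Markov's inequality, valid for $b\ge0$:
\begin{equation}\label{eqn:Markov}
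\int e^{V}d\mu\le e^b\quad\Longrightarrow\quad\|V_+\|_{L^2(\mu)}\le b+2.
\end{equation}

Under the normal law $\mathcal N(x,r^2I)$ on $\R^d$, the function $\psi_{xy}$ has mean $|xy|^2$ and standard deviation $2r|xy|$, whatever the dimension. The next two lemmas recover this size from above and from below when the entropy drops slowly.

\begin{lemma}[Upper bound]\label{lem:upper}
Let $\mu$ be $(x,r,\vartheta)$-Gaussian, $m\ge1$ and $0<\sigma\le r$. Suppose that $\Theta(x,s)\le\vartheta+m\sigma/s$ for $0<s\le\sigma$. Then, for all $y\in X$,
\[
\big\|(\psi_{xy}-|xy|^2)_+\big\|_{L^2(\mu)}\le Cr\big(\sqrt m\,|xy|+m\sigma\big).
\]
\end{lemma}
\begin{proof}
Assume $\delta:=|xy|>0$. For each $z$ in the support of $\mu$, fix a geodesic from $x$ to $z$ and put
\[
u:=|xz|/r,\qquad z_s:=[x,z]_{s/r},\qquad\xi_s:=-\Gamma_x(y,z_s)/(s\delta),\qquad0<s\le r.
\]
Thus $|yz_s|^2=\delta^2+s^2u^2+2s\delta\xi_s$ and $|\xi_s|\le u$. By \eqref{eqn:concave}, $\psi_{xy}-\delta^2=2r\delta\xi_r\le2r\delta\xi_\sigma$. It remains to estimate the bounded function $N(s):=\|(\xi_s)_+\|_{L^2(\mu)}$ at $s=\sigma$. We do so by contracting towards $x$ and then moving a little towards $y$. Where $\xi_s$ is large, this increases the Gaussian weight.

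Fix $s\le\sigma$ and $0<\tau\le\delta/s$. Let $t=s/8$, $\theta=\tau t/\delta\le1/8$, $p=z_t$ and $q=[p,y]_\theta$. By \eqref{eqn:opposite} and \eqref{eqn:concave},
\[
-\Gamma_p(x,q)\le\tfrac17\Gamma_p(z_s,q)\le\tfrac\theta7\Gamma_p(z_s,y)=\tfrac\theta7\big(-7t^2u^2+t\delta(\xi_t-8\xi_s)\big).
\]
Inserting this into $|xq|^2=t^2u^2+\theta^2|py|^2-2\Gamma_p(x,q)$ gives
\[
|xq|^2\le t^2\big((1-\theta)^2u^2+\tau^2-2\tau\zeta\big),\qquad\zeta:=\tfrac87\xi_s-(\tfrac17+\theta)\xi_t.
\]
Since $q=[y,p]_{1-\theta}$, the map $z\mapsto q$ sends $e^\vartheta\mu/g_{x,r}$ to a packing at scale $t'=(1-\theta)t\ge s/10$. Integrating $g_{x,t'}$ against it, we get
\[
\int\exp\Big(\frac{\tau(\zeta-\tau/2)}{(1-\theta)^2}\Big)d\mu\le e^{\Theta(x,t')-\vartheta}\le e^{10D},\qquad D:=m\sigma/s\ge1.
\]
By \eqref{eqn:Markov}, $\|\zeta_+\|_{L^2(\mu)}\le\tau/2+12D/\tau$. Choose $\tau=\min\{\sqrt D,\delta/s\}$. Since $\frac78(\frac17+\theta)\le\frac14$,
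\[
N(s)\le\tfrac14N(s/8)+13\big(\sqrt{m\sigma/s}+m\sigma/\delta\big).
\]
As $\sqrt8<4$, iteration yields $N(\sigma)\le C(\sqrt m+m\sigma/\delta)$.
\end{proof}

\begin{corollary}\label{cor:continuity}
Let $0<\sigma\le r$, and suppose that $\Theta(x,s)\le\Theta(x,r)+\sigma/s$ for $0<s\le\sigma$. If $|xy|\le r$, then $\Theta(y,r)\ge\Theta(x,r)-C(|xy|+\sigma)/r$.
\end{corollary}
\begin{proof}
Take an $(x,r,\vartheta)$-Gaussian measure with $\Theta(x,r)-1<\vartheta<\Theta(x,r)$. Apply Jensen's inequality to \eqref{eqn:change.center}, use Lemma \ref{lem:upper} with $m=2$, and let $\vartheta\uparrow\Theta(x,r)$.
\end{proof}

\begin{lemma}[Lower bound]\label{lem:lower}
There is an absolute constant $\gamma\in(0,1/10)$ with the following property. Let $0<\delta=|xy|\le r/4$. For $v\in\{x,y\}$, let $\mu_v$ be $(v,r,\vartheta)$-Gaussian and supported in $B(v,2K^2r)$, and suppose that $\Theta(v,s)\le\vartheta+5\gamma\delta/s$ for $0<s\le\delta$. Then $\mu_v(|\psi_{xy}|>r\delta/4)\ge\gamma$ for at least one $v\in\{x,y\}$.
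\end{lemma}
\begin{proof}
Suppose not. Let $\mu_v'$ be the image of $\mu_v$ under $[v,\cdot]_{\delta/r}$, and let $\mu_v''$ be the image of its restriction to $\{|\psi_{xy}|\le r\delta/4\}$. Each $\mu_v''$ has mass at least $1-\gamma$. By \eqref{eqn:concave}, $\psi_{xy}\ge\delta^2/2$ on the support of $\mu_x''$, and $\psi_{xy}\le-\delta^2/2$ on that of $\mu_y''$. By \eqref{eqn:small.move}, no set of diameter at most $\delta/K^3$ meets both supports. Hence $e^\vartheta(\mu_x''/g_{x,\delta}+\mu_y''/g_{y,\delta})$ is a packing at scale $\delta$, and
\[
e^{5\gamma}\ge e^{\Theta(x,\delta)-\vartheta}\ge1-\gamma+\int e^{-\psi_{yx}/2\delta^2}\,d\mu_y''.
\]
Lemma \ref{lem:upper}, applied to $\mu_y'$ with $m=1$ and $\sigma=\delta$, shows that $\psi_{yx}\le C\delta^2$ on a set of $\mu_y'$-measure at least $3/4$. This set has $\mu_y''$-measure at least $1/2$. So the integral is at least a constant $c>0$ that does not depend on $\gamma$, a contradiction for small $\gamma$.
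\end{proof}

\section{Euclidean distortion}\label{sec:distortion}
By Example \ref{eg:aligned}, the following theorem covers orbit spaces and Alexandrov spaces of nonnegative curvature.

\begin{theorem}[Distortion in dimension $d$]\label{thm:main}
Every $d$-aligned geodesic space $X$, $d\ge2$, satisfies $c_2(X)\le C\sqrt{d\log d}$.
\end{theorem}

By the usual compactness argument for Gram matrices, $c_2(X)$ is the supremum of $c_2(S)$ over finite $S\subset X$. We fix such a set $S$. The embedding has two kinds of coordinates, according to whether the entropy drops near the scale of a given pair.

\subsection{Scales at which the entropy drops}
Define
\begin{equation}\label{eqn:drop}
m(x,r):=\sum_{i\in\Z}2^{-|i|}\big(\Theta(x,2^ir)-\Theta(x,2^{i+1}r)\big),
\end{equation}
and let $S(r,m):=\{x\in S:m(x,r)\le m\}$. By Lemma \ref{lem:entropy},
\begin{gather}
\sum_{r\text{ dyadic}}m(x,r)\le15d\log K,\label{eqn:telescope}\\
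|\Theta(x,s)-\Theta(x,r)|\le2m(x,r)\max\{s/r,r/s\}.\label{eqn:window}
\end{gather}

\begin{proposition}\label{prop:drop}
There is an absolute constant $\Lambda\ge2$ with the following property. For $r>0$ and $1\le m\le K^{3/2}$, there is a $C$-Lipschitz map $f_{r,m}:S\to\cH$ of constant norm $r$ such that $\|f_{r,m}(x)-f_{r,m}(y)\|\ge cr$ whenever
\[
x,y\in S(r,m)\quad\text{and}\quad\Lambda\sqrt m\,r\le|xy|\le5\Lambda\sqrt m\,r.
\]
\end{proposition}
\begin{proof}
First let $U\subset S(r,m)$ have diameter at most $K^2r$. For $x\in U$ put $\vartheta_x=\Theta(x,4r)-1$. By Lemma \ref{lem:entropy}, there is an $(x,4r,\vartheta_x)$-Gaussian measure $\mu_x$ supported in $B(x,4Kr)$. Let $\mu_x'$ be its image under $[x,\cdot]_{1/4}$.

By \eqref{eqn:window}, $\Theta(x,s)\le\vartheta_x+11mr/s$ for $s\le r$. So Lemma \ref{lem:upper} gives, for $x,y\in U$,
\begin{equation}\label{eqn:B.upper}
\int(\psi_{xy})_+\,d\mu\le2|xy|^2+Cmr^2,\qquad\mu\in\{\mu_x,\mu_x'\}.
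\end{equation}
By \eqref{eqn:change.center}, Jensen's inequality and symmetry in $x$ and $y$,
\begin{equation}\label{eqn:B.levels}
|\vartheta_x-\vartheta_y|\le|xy|^2/16r^2+Cm.
\end{equation}
Returning to \eqref{eqn:change.center}, we obtain $\int\exp\big(-(\psi_{xy}+2|xy|^2)/32r^2\big)d\mu_x\le e^{Cm}$. By \eqref{eqn:Markov}, the negative part of $\psi_{xy}+2|xy|^2$ has $\mu_x$-integral at most $Cmr^2$. Now \eqref{eqn:concave} with $\lambda=1/4$ yields
\begin{equation}\label{eqn:B.lower}
\int\big(\tfrac14|xy|^2-\psi_{xy}\big)_+\,d\mu_x'\le Cmr^2.
\end{equation}

The measures $\mu_x'$ may have disjoint supports, so we round them to a common set. Apply Lemma \ref{lem:common}(ii) to the union $Y$ of their supports, and define vectors on $\cA$ by
\[
P_x(A):=\sum_{z\in A}\frac{\mu_x'(z)\,\nu(A)}{\sum_{A'\ni z}\nu(A')},\qquad Q_x(A):=\frac{\nu(A)g_{x,r}(z_A)}{2Z(x,r)}.
\]
Then $P_x$ has mass $1$ and $Q_x$ has mass at most $1$. We evaluate functions on $X$ at $A\in\cA$ through the point $z_A$. By \eqref{eqn:small.move}, the bounds \eqref{eqn:B.upper} and \eqref{eqn:B.lower} remain true for $P_x$ in place of $\mu_x'$, and
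\[
P_y(A)\le\nu(A)\mu_y'(A)\le2e^{-\vartheta_y}\nu(A)g_{y,r}(z_A).
\]
Using \eqref{eqn:B.upper} and \eqref{eqn:B.levels}, we conclude that
\[
\KL(P_y\,\|\,Q_x)\le\log4+\Theta(x,r)-\vartheta_y+\int\frac{\psi_{yx}}{2r^2}\,dP_y\le C\Big(m+\frac{|xy|^2}{r^2}\Big).
\]
Theorem \ref{thm:smoothing}, with $\sigma^2=mr^2$ and $h=Cm$, provides mixtures $F_x=\sum_v\kappa(x,v)P_v$ such that $\sum_v\kappa(x,v)|xv|^2\le mr^2$ and $f_U(x):=r\sqrt{F_x}$ is $C$-Lipschitz.

Next we show that $f_U$ separates distant points. Since $\psi_{xy}=\psi_{vy}-\psi_{vx}$ and $|xy|^2\le2|xv|^2+2|vy|^2$,
\[
\tfrac18|xy|^2-\psi_{xy}\le\tfrac14|xv|^2+\big(\tfrac14|vy|^2-\psi_{vy}\big)_++(\psi_{vx})_+.
\]
Integrating the right side against $P_v$ and averaging over $v$ gives $\int(\frac18|xy|^2-\psi_{xy})_+\,dF_x\le Cmr^2$. If $|xy|\ge\Lambda\sqrt m\,r$ and $\Lambda$ is large, then $F_x(\psi_{xy}>0)\ge3/4$. By symmetry, $F_y(\psi_{xy}>0)\le1/4$. Hence $\|f_U(x)-f_U(y)\|\ge r/3$.

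Finally, apply Lemma \ref{lem:local} to $S(r,m)$ with $a=5\Lambda\sqrt m\,r$. This is allowed, since $50da\le K^2r$ when $C_0$ is large. Extend the resulting map to $S$ by Lemma \ref{lem:aligned}(ii) and compose it with $T_r$.
\end{proof}

\subsection{Scales at which the entropy is flat}
There may be arbitrarily many such scales, so all those with the same entropy must be served by a single map. Fix $\vartheta\in\R$. Call $\sigma>0$ {\it admissible} for $x$ if
\[
\Theta(x,s)\le\vartheta+5\gamma\sigma/s,\qquad0<s\le\sigma.
\]
By monotonicity of $\Theta$, every larger number is then admissible too. Given a constant $J\ge16$, we call a pair $x\ne y$ in $S$ {\it $\vartheta$-flat} if, for both $v\in\{x,y\}$, the number $|xy|/J$ is admissible for $v$ and $\Theta(v,J|xy|)\ge\vartheta+2\gamma$.

\begin{proposition}\label{prop:flat}
If $J$ is a sufficiently large absolute constant, then for every $\vartheta$ there is a $C$-Lipschitz map $f_\vartheta:S\to\cH$ with $\|f_\vartheta(x)-f_\vartheta(y)\|\ge c|xy|$ for all $\vartheta$-flat pairs.
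\end{proposition}
\begin{proof}
The constants $C,c$ in this proof do not depend on $J$. Let $S'$ be the set of points that belong to a flat pair. For $x\in S'$, let $\sigma(x)$ be the least value of $|xy|/J$ over flat pairs containing $x$. It is admissible for $x$.

{\it Step 1: one scale.} Fix $r>0$ and let
\[
S_r:=\{x\in S':\sigma(x)\le r,\ \Theta(x,r)\ge\vartheta+\gamma\}.
\]
We construct a $C$-Lipschitz map $h_r:S\to\cH$ of constant norm $r$ such that
\begin{equation}\label{eqn:one.scale}
\|h_r(x)-h_r(y)\|\ge c|xy|\quad\text{for flat pairs in $S_r$ with }|xy|\le r/4.
\end{equation}
Let $U\subset S_r$ have diameter at most $K^2r$, and take $\rho$ from Lemma \ref{lem:common}(i). For $x\in U$ we have $e^\vartheta\le\int g_{x,r}\,d\rho\le e^{\vartheta+1}$. So the normalization $\mu_x$ of $g_{x,r}\rho$ is $(x,r,\vartheta)$-Gaussian, and it is supported in $B(x,2K^2r)$. Put $h(x):=re^{-\vartheta/2}\sqrt{g_{x,r}}\in L^2(\rho)$. Then $\|h(x)\|\le2r$ and
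\[
\|h(x)-h(y)\|^2=r^2e^{-\vartheta}\int\max\{g_{x,r},g_{y,r}\}\big(1-e^{-|\psi_{xy}|/4r^2}\big)^2d\rho.
\]
By Lemma \ref{lem:lower}, this is at least $c|xy|^2$ for flat pairs with $|xy|\le r/4$. For all $x,y\in U$, it is at most $r^{-2}\big(\int(\psi_{xy})_+^2\,d\mu_x+\int(\psi_{yx})_+^2\,d\mu_y\big)$. Using Lemma \ref{lem:upper} with $m=1$ if $|xy|\le r$, and $\|h\|\le2r$ otherwise, we get
\begin{equation}\label{eqn:almost.Lipschitz}
\|h(x)-h(y)\|\le C\big(|xy|+\sigma(x)+\sigma(y)\big).
\end{equation}

To remove the additive error, go through $U$ in order of increasing $\sigma$, and keep $x$ unless a point already kept lies in $B(x,\sigma(x))$. By \eqref{eqn:almost.Lipschitz}, $h$ is $C$-Lipschitz on the kept points. Let $f_U$ be a $C$-Lipschitz extension from these points to $U$. Each $x\in U$ is within $\sigma(x)$ of a kept point $x^*$ with $\sigma(x^*)\le\sigma(x)$, so $\|f_U(x)-h(x)\|\le C\sigma(x)$. For a flat pair we have $\sigma(x),\sigma(y)\le|xy|/J$, so $f_U$ inherits the lower bound when $J$ is large. To obtain $h_r$, apply Lemma \ref{lem:local} to $S_r$ with $a=r$, extend to $S$, and compose with $T_r$.

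{\it Step 2: choosing the scale.} Let $R(x)$ be the smaller of $16\diam S$ and
\[
\inf\big\{|xv|+16s/J:\ v\in S,\ s>0,\ \Theta(v,s)<\vartheta+\gamma\big\}.
\]
The function $R$ is $1$-Lipschitz. For dyadic $r$, put $\omega_r:=(1-\frac12|R/r-3|)_+$. It is $(1/r)$-Lipschitz, and at most three of the $\omega_r$ are nonzero at any point. By \eqref{eqn:cutoff}, the map $f_\vartheta:=\bigoplus_r\omega_rh_r$ is $C$-Lipschitz.

Let $x,y$ be a flat pair and $\delta=|xy|$. Apply Corollary \ref{cor:continuity} at scale $J\delta$ with $\sigma=\delta/J$. For large $J$ it gives
\[
\Theta(v,J\delta)\ge\Theta(x,J\delta)-C/J\ge\vartheta+\gamma,\qquad v\in B(x,16\delta).
\]
So $\Theta(v,s)<\vartheta+\gamma$ forces $|xv|>16\delta$ or $s>J\delta$, and therefore $R(x)\ge16\delta$. Choose a dyadic $r$ with $2r\le R(x)<4r$. Then $\delta\le r/4$, $\omega_r(x)\ge1/2$, and $R(x),R(y)>r$. By the definition of $R$, the last inequalities imply $\Theta(x,r),\Theta(y,r)\ge\vartheta+\gamma$. Thus $x,y\in S_r$, and we conclude by \eqref{eqn:one.scale} and \eqref{eqn:cutoff}.
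\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\eta:=\gamma/(12\Lambda J)$. For dyadic $r$ and integers $j\ge1$, put
\[
\omega_{r,j}(x):=\min\big\{1,\ \dist\big(x,S(2r,4^{j-1}\eta)\big)/r\big\},
\]
where the distance to the empty set is infinite. This vanishes unless $m(x,2r)>4^{j-1}\eta$. By \eqref{eqn:telescope}, only finitely many $\omega_{r,j}$ are not identically zero, and these have $4^j\le60\eta^{-1}d\log K\le K^{3/2}$. Using these indices and the levels $\vartheta\in\gamma\Z\cap[-1,5d\log K]$, define
\[
\Phi:=\bigoplus_\vartheta f_\vartheta\ \oplus\ \bigoplus_{r,j}2^j\omega_{r,j}f_{r,4^j}.
\]
There are $O(d\log K)$ levels. By \eqref{eqn:cutoff}, the summand with index $(r,j)$ is $C2^j$-Lipschitz. Summing a geometric series in $j$ and using \eqref{eqn:telescope}, we get
\[
\frac{\|\Phi(x)-\Phi(y)\|^2}{|xy|^2}\le Cd\log K+C\sum_r\big(m(x,2r)+m(y,2r)\big)\le Cd\log K.
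\]
Since $K=C_0d$, it remains to prove that $\|\Phi(x)-\Phi(y)\|\ge c|xy|$ for $x\ne y$.

Choose a dyadic $r_0$ with $2\Lambda r_0\le|xy|<4\Lambda r_0$, and let $r_j=2^{-j}r_0$. Let $\beta\in(0,1/2)$ be a small absolute constant. Let $j\ge0$ be the least integer such that both $x$ and $y$ are within $\beta r_j$ of $S(r_j,4^j\eta)$. It exists because this set equals $S$ for large $j$. Let $x',y'$ be nearest points to $x,y$ in this set. Then $\delta:=|x'y'|$ lies in $[\Lambda r_0,5\Lambda r_0]$.

Suppose that $j\ge1$. Since $\sqrt{4^j}\,r_j=r_0$, Proposition \ref{prop:drop} applies to $x',y'$ and $f=f_{r_j,4^j}$. For small $\beta$ it gives
\[
\|f(x)-f(y)\|\ge cr_j-2C\beta r_j\ge cr_j/2.
\]
By the minimality of $j$, we have $\omega_{r_j,j}\ge2\beta$ at $x$ or at $y$. By \eqref{eqn:cutoff}, $\|\Phi(x)-\Phi(y)\|\ge c\beta2^{j-1}r_j=c\beta r_0/2$, as required.

Suppose that $j=0$. By \eqref{eqn:window}, for $v\in\{x',y'\}$ and $s\le\delta/J$,
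\begin{equation}\label{eqn:is.flat}
\Theta(v,s)\le\Theta(v,J\delta)+10\Lambda J\eta+2\eta\delta/s\le\Theta(v,J\delta)+\gamma\delta/(Js).
\end{equation}
By Corollary \ref{cor:continuity}, $\Theta(x',J\delta)$ and $\Theta(y',J\delta)$ differ by at most $C/J$, which is at most $\gamma$ for large $J$. So both lie in $[\vartheta+2\gamma,\vartheta+4\gamma]$ for one of our levels $\vartheta$. By \eqref{eqn:is.flat}, the pair $x',y'$ is $\vartheta$-flat. Proposition \ref{prop:flat} now gives $\|f_\vartheta(x)-f_\vartheta(y)\|\ge c\delta-2C\beta r_0\ge c\delta/2$ for small $\beta$. This completes the proof.
\end{proof}

\section{Finite subsets of Wasserstein space}\label{sec:finite}
Theorem \ref{thm:smoothing} does not involve the dimension. Replacing Gaussian measures by uniform measures on balls gives the following result, which implies \eqref{eqn:finite.intro} by Example \ref{eg:aligned}(iii).

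\begin{theorem}[Distortion of $n$ points]\label{thm:finite}
Every aligned space $S$ with $n\ge2$ points satisfies $c_2(S)\le C\sqrt{\log n}$.
\end{theorem}
\begin{proof}
Let $V(x,r)=\log\#B(x,r)$. In this proof we redefine
\[
m(x,r):=\sum_{i\ge0}2^{-i}\big(V(x,2^{i+1}r)-V(x,2^ir)\big),
\]
and define $S(r,m)$ accordingly. Then $\sum_{r\text{ dyadic}}m(x,r)\le2\log n$, and $V(x,2^{i+1}r)-V(x,r)\le2^im(x,r)$ for $i\ge0$.

Let $\eta=1/100$. Fix a dyadic $r$ and $j\ge1$, and put $U=S(r,4^j\eta)$. Let $P_x$ be uniform on $B(x,r)$. Let $Q_x$ be the mixture of the uniform measures on $B(x,2^ir)$, $i\ge1$, with weights $2^{-i}$. For $x,y\in U$, take the least $i\ge1$ with $2^ir\ge|xy|+r$. Then $B(y,r)\subset B(x,2^ir)\subset B(y,2^{i+1}r)$, so
\[
\KL(P_y\,\|\,Q_x)\le i\log2+2^im(y,r)\le C4^j(1+|xy|^2/r^2).
\]
Apply Theorem \ref{thm:smoothing} with $\sigma=r$. By Markov's inequality, $F_x(B(x,4r))\ge8/9$. Extend $x\mapsto r\sqrt{F_x}$ to $S$ and compose with $T_r$. We obtain a $C2^j$-Lipschitz map $f_{r,j}$ of constant norm $r$, with $\|f_{r,j}(x)-f_{r,j}(y)\|\ge cr$ for $x,y\in U$ such that $|xy|>8r$.

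Let $\Phi=\bigoplus_{r,j}\omega_{r,j}f_{r,j}$, where $\omega_{r,j}=\min\{1,2^j\dist(\cdot,S(r,4^{j-1}\eta))/r\}$. The summand with index $(r,j)$ is $C2^j$-Lipschitz and vanishes at $x$ unless $m(x,r)>4^{j-1}\eta$. As in the previous proof, $\Phi$ is therefore $C\sqrt{\log n}$-Lipschitz.

Given $x\ne y$, choose a dyadic $r$ with $16r\le|xy|<32r$. For a small absolute constant $\beta$, let $j\ge0$ be least such that $x,y$ are within $\beta2^{-j}r$ of points $x',y'\in S(r,4^j\eta)$. The balls $B(x',r)$ and $B(y',r)$ are disjoint, and both lie in $B(x',64r)\cap B(y',64r)$. Hence $32m(v,r)\ge\log2$ for some $v\in\{x',y'\}$, which excludes $j=0$. Now $\|f_{r,j}(x)-f_{r,j}(y)\|\ge cr-2C\beta r$, and $\omega_{r,j}\ge2\beta$ at $x$ or at $y$ by minimality. By \eqref{eqn:cutoff}, $\|\Phi(x)-\Phi(y)\|\ge c|xy|$.
\end{proof}

The bound is optimal. Andoni, Naor and Neiman \cite{ANN18} showed that the square root of any finite metric embeds into $(\mathcal P_2(\R^3),\mathcal W_2)$ with distortion arbitrarily close to $1$. For the square root of the graph metric of a bounded degree expander on $n$ vertices, the spectral gap forces Euclidean distortion at least $c\sqrt{\log n}$.

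\appendix
\section{Additional proofs}

\begin{proof}[Proof of Lemma \ref{lem:local}]
Let $R=25da$, and let $\mathcal O$ be a maximal $R/2$-separated subset of $S$. Define $t(x)\in\R^{\mathcal O}$ by $t_o(x)=(1-|xo|/R)_+$. It has at most $5^d$ nonzero entries by Lemma \ref{lem:aligned}(i). In the $\ell_{2d}$ norm, we thus have
\[
\|t(x)\|_{2d}\ge1/2,\qquad\|t(x)-t(y)\|_{2d}\le4|xy|/R.
\]
So $t/\|t\|_{2d}$ is $(16/R)$-Lipschitz. By H\"older's inequality, the entrywise $d$-th power is $\sqrt2d$-Lipschitz from the unit sphere of $\ell_{2d}$ to that of $\ell_2$. Hence $u_o:=(t_o/\|t\|_{2d})^d$ defines a $(1/a)$-Lipschitz map $u$ into the unit sphere of $\ell_2$.

Let $f_o=T_a\circ f_{B(o,R)}$ and $f=\bigoplus_ou_of_o$, where the summand is zero outside $B(o,R)$. By \eqref{eqn:cutoff},
\[
\|f(x)-f(y)\|^2=a^2\|u(x)-u(y)\|^2+\sum_ou_o(x)u_o(y)\|f_o(x)-f_o(y)\|^2.
\]
This is at most $2|xy|^2$. If $|xy|\le a$, then $\sum_ou_o(x)u_o(y)\ge1/2$, and the lower bound follows from \eqref{eqn:truncation}.
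\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:common}]
Write $\bar g_x=g_{x,r}/Z(x,r)$. Given a probability vector $\pi$ on $U$, let $\varphi=\sum_x\pi(x)\bar g_x$. By \eqref{eqn:small.move}, each $\bar g_x$, and hence $\varphi$, varies by a factor of at most $e^{4/K}$ on any subset of $U^+$ of diameter at most $r/K^3$.

(i) Let $\rho_x$ be the packing from Lemma \ref{lem:entropy}, and put
\[
\rho=e^{-8/K}\sum_x\pi(x)\frac{\bar g_x}{\varphi}\,\rho_x.
\]
The coefficients $\pi(x)\bar g_x/\varphi$ sum to $1$ and vary by a factor of at most $e^{8/K}$ on the sets above, so $\rho$ is a packing at scale $r$. Also $\int\varphi\,d\rho\ge e^{-8/K}(1-2/K)\ge e^{-12/K}$. The packings supported in the union of the supports of the $\rho_x$ form a compact convex set. Since $\pi$ is arbitrary, the minimax theorem gives the claim.

(ii) By linear programming duality, the minimum of $\sum_A\nu(A)\varphi(z_A)$ under the covering constraints equals the largest mass of a measure $\chi$ on $Y$ with $\chi(A)\le\varphi(z_A)$ for all $A\in\cA$. For such $\chi$, the measure $\rho=\chi/(2\varphi)$ is a packing at scale $r$, so $\chi(Y)=2\int\varphi\,d\rho\le2$. We may restrict to $\nu\le1$, and the minimax theorem again gives the claim.
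\end{proof}

\end{document}
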